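\documentclass[12pt]{article}
\usepackage[top=3cm,bottom=3cm,left=2.55cm,right=2.55cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\spl}{\mathrm{sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcomm{}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\tOm}{\widetilde\Omega}

\begin{document}
\title{\bf\Large MaxCut in graphs with sparse neighborhoods:\\ improved bounds and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The surplus of a graph with $m$ edges is the size of its largest cut minus $m/2$. Deng, Hou, Lin and Zeng bounded the surplus of graphs in which every vertex of degree $d$ lies in $O(d^{2-\epsilon})$ triangles. In terms of $m$, the exponent of their bound tends to $1/2$ as $\epsilon\to0$. We prove that such graphs have surplus at least $m^{(5+3\epsilon)/(8+4\epsilon)-o(1)}$, which is stronger for every $\epsilon\in(0,1/5)$, and we show that their bound is tight for every $\epsilon\ge1/3$. The same method gives surplus $m^{5/8-o(1)}$ for $K_r$-free graphs.

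In the other direction, for every large $t$ we construct $K_{t,t}$-free graphs with $m$ edges and surplus $O(m^{2/3+80t^{-1/3}})$. This disproves the conjecture of Alon, Bollob\'as, Krivelevich and Sudakov that $H$-free graphs have surplus $\Omega(m^{3/4+\epsilon(H)})$. It also disproves a conjecture of Alon, Krivelevich and Sudakov on $K_{s,t}$-free graphs and a conjecture of Carlson, Kolla, Li, Mani, Sudakov and Trevisan on degenerate graphs.

\medskip
\textbf{2020 Mathematics Subject Classification}: primary 05C35; secondary 05C50

\textbf{Keywords}: MaxCut, surplus, $H$-free graph, least eigenvalue
\end{abstract}

\section{Introduction}
Let $\mathrm{mc}(G)$ be the largest size of a cut in a graph $G$ with $m$ edges. A random cut contains half of the edges on average, so the quantity of interest is the \emph{surplus} $\spl(G)=\mathrm{mc}(G)-m/2$. Edwards \cite{Ed} proved that $\spl(G)=\Omega(\sqrt m)$, and complete graphs attain this order.

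Forbidding a subgraph forces a larger surplus. Write $\spl(m,H)$ for the minimum surplus of an $H$-free graph with $m$ edges. Alon \cite{A} proved that $\spl(m,K_3)=\Theta(m^{4/5})$, and much of the later work has been guided by the following conjecture.

\begin{conjecture}[Alon, Bollob\'as, Krivelevich and Sudakov \cite{ABKS}]\label{c:abks}
Every graph $H$ admits a constant $\epsilon(H)>0$ with $\spl(m,H)=\Omega(m^{3/4+\epsilon(H)})$.
\end{conjecture}

Glock, Janzer and Sudakov \cite{GJS} showed that $\spl(m,K_r)=\Omega(m^{1/2+3/(4r-2)})$. Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} obtained the first exponent above $1/2$ that is independent of $r$. Janzer, Tomon and Yip \cite{JTY} raised it to $0.55-o(1)$. The best exponent known to us is $0.614-o(1)$, due to Yip \cite{Y}, who notes that numerical optimization gives $0.616$. A companion conjecture concerns degenerate graphs.

\begin{conjecture}[Carlson, Kolla, Li, Mani, Sudakov and Trevisan \cite{CKL}]\label{c:ckl}
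For fixed $H$, every $H$-free $d$-degenerate graph with $m$ edges has surplus $\Omega(m/\sqrt d)$.
\end{conjecture}

A main route to these conjectures goes through sparse neighborhoods. A graph is \emph{$(c,\epsilon)$-sparse} if the neighborhood of each vertex $v$ spans at most $c\,d(v)^{2-\epsilon}$ edges. The next theorem extends results of Shearer \cite{Sh} and of Alon, Krivelevich and Sudakov \cite{AKS}.

\begin{theorem}[Deng, Hou, Lin and Zeng \cite{DHLZ}]\label{t:dhlz}
Fix $c>0$ and $\epsilon\in[0,1]$, and let $\tau=\min\{\epsilon,1/2\}$. Every $(c,\epsilon)$-sparse graph $G$ on $n$ vertices satisfies
\begin{equation}\label{e:dhlz}
\spl(G)=\Omega\Big(\sum_{v\in V(G)}d(v)^\tau+\frac1n\sum_{uv\in E(G)}(d(u)d(v))^\tau\Big).
\end{equation}
\end{theorem}

For a $d$-regular graph on $\Theta(d^{1+\tau})$ vertices, both terms in \eqref{e:dhlz} have order $m^{(1+2\tau)/(2+\tau)}$. This is the exponent that \cite{DHLZ} derives for $H$-free graphs. Our first result improves it for small $\epsilon$. Here and below, $\tOm$ hides a power of $\log m$ that depends only on the fixed parameters.

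\begin{theorem}\label{t:lower}
Let $G$ be a graph with $m\ge2$ edges.
\begin{itemize}
\item[$(\mathrm i)$] If $G$ is $(c,\epsilon)$-sparse for fixed $c>0$ and $\epsilon\in(0,1]$, then $\spl(G)=\tOm\big(m^{(5+3\epsilon)/(8+4\epsilon)}\big)$.
\item[$(\mathrm{ii})$] If $G$ is $K_r$-free for fixed $r\ge3$, then $\spl(G)=\tOm(m^{5/8})$.
\end{itemize}
\end{theorem}
\noindent{\bf Remarks.}
\begin{itemize}
\item The exponent in (i) exceeds $(1+2\tau)/(2+\tau)$ exactly when $\epsilon<1/5$. As $\epsilon\to0$ it tends to $5/8$ rather than $1/2$.
\item Part (ii) improves the bounds of \cite{GJS,Y} for all $r\ge7$. Yip \cite{Y} identifies $5/8$ as the limit of the method used there.
\end{itemize}

Both parts come from an eigenvalue estimate. We write $-\lambda(G)$ for the least adjacency eigenvalue of $G$, and $t(G)$ for the number of triangles.

\begin{theorem}\label{t:eig}
Let $G$ have $n$ vertices, average degree $d>0$ and maximum degree at most $Kd$.
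\begin{itemize}
\item[$(\mathrm i)$] If $t(G)<nd^2/200$, then $\lambda(G)\ge10^{-3}K^{-1}(d^2/n)^{1/4}$.
\item[$(\mathrm{ii})$] If $t(G)<nd^2/800$, then $\spl(G)\ge10^{-5}K^{-2}n^{3/4}d^{1/2}$.
\end{itemize}
\end{theorem}

For $d=\Omega(n)$, bounds of this order are known \cite{Y}. The new point is the dependence on the density. For larger $\epsilon$, Theorem \ref{t:dhlz} cannot be improved. Its authors proved that \eqref{e:dhlz} is tight for $\epsilon\le1/3$ and asked about the remaining range.

\begin{theorem}\label{t:tight}
For each $\epsilon\in[1/3,1]$ there are regular $(4,\epsilon)$-sparse graphs of arbitrarily large degree in which the surplus and both terms of \eqref{e:dhlz} are $\Theta(m^{(1+2\tau)/(2+\tau)})$.
\end{theorem}

Conjecture \ref{c:ckl} predicts that a forbidden subgraph always allows one to take $\tau=1/2$. Our last theorem shows that this is false, and that Conjecture \ref{c:abks} is false as well.

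\begin{theorem}\label{t:upper}
Fix $t\ge10^9$ and let $\eta_t=80t^{-1/3}$.
\begin{itemize}
\item[$(\mathrm i)$] For arbitrarily large $d$ there is a $K_{t,t}$-free graph $G$ with all degrees $(1+o(1))d$ and $\lambda(G)\le3d^{1/3+2\eta_t}$.
\item[$(\mathrm{ii})$] $\spl(m,K_{t,t})=O(m^{2/3+\eta_t})$.
\end{itemize}
\end{theorem}
\noindent{\bf Remarks.}
\begin{itemize}
\item Since $\eta_t\le0.08$, the exponents in (i) and (ii) are below $1/2$ and $3/4$, respectively.
\item As $r\to\infty$, the exponent of $\spl(m,K_r)$ is now confined to $[5/8,\,2/3+o(1)]$. We do not determine it.
\end{itemize}

Section \ref{s:app} collects the consequences for $H$-free graphs. Theorems \ref{t:lower}, \ref{t:eig} and \ref{t:tight} are proved in Section \ref{s:lower}, and Theorem \ref{t:upper} in Section \ref{s:upper}. These two sections are independent, apart from the standard facts in Lemma \ref{l:facts}. Section \ref{s:rem} discusses what remains open.

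\noindent{\bf Notations}: Graphs are finite and simple, and logarithms are to base $2$. For matrices, $X\circ Y$ is the entrywise product, $\langle X,Y\rangle=\tr(X^{\mathsf T}Y)$, and $\|X\|$ is the Frobenius norm. We write $X\succeq Y$ if $X-Y$ is positive semidefinite. For a vector $x$, let $D_x$ be the diagonal matrix with diagonal $x$. For $f:\F_2^M\to\mathbb R$ we put $\hat f(\xi)=\E_xf(x)(-1)^{\xi\cdot x}$ and $\|\hat f\|_1=\sum_\xi|\hat f(\xi)|$.

\section{Applications of Theorems \ref{t:lower} and \ref{t:upper}}\label{s:app}
Let $\mathrm{ex}(n,B)$ denote the Tur\'an number of a graph $B$. For $\epsilon<1/5$, the following result improves the exponent $(1+2\tau)/(2+\tau)$ proved in \cite{DHLZ} under the same hypothesis.

\begin{theorem}\label{t:H}
Suppose that deleting some vertex of $H$ leaves a graph $B$ with $\mathrm{ex}(n,B)=O(n^{2-\epsilon})$, where $\epsilon\in(0,1]$. Then $\spl(m,H)=\tOm\big(m^{(5+3\epsilon)/(8+4\epsilon)}\big)$.
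\end{theorem}
\begin{proof}[\bf Proof]
Neighborhoods in an $H$-free graph are $B$-free, so Theorem \ref{t:lower}(i) applies.
\end{proof}

\subsection{Surplus with exponent less than 3/4}
\begin{corollary}
Conjectures \ref{c:abks} and \ref{c:ckl} fail for every graph $H$ that contains $K_{t,t}$ with $t=10^9$. In particular, they fail for all large cliques.
\end{corollary}
\begin{proof}[\bf Proof]
Every $K_{t,t}$-free graph is $H$-free, so $\spl(m,H)=O(m^{0.747})$ by Theorem \ref{t:upper}(ii). The graphs in Theorem \ref{t:upper}(i) are $2d$-degenerate. By Lemma \ref{l:facts}(a) below, their surplus is $O(m\lambda(G)/d)=O(m/d^{0.506})$.
\end{proof}

\subsection{$K_{s,t}$-free graphs}
Alon, Krivelevich and Sudakov proved the following statement for $s\in\{2,3\}$.

\begin{conjecture}[Alon, Krivelevich and Sudakov \cite{AKS}]\label{c:aks}
If $t\ge s\ge2$, then $\spl(m,K_{s,t})=\Omega(m^{3/4+1/(8s-4)})$.
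\end{conjecture}

For general $s$, the exponent obtained in \cite{DHLZ} is $1/2+3/(4s-2)$. The K\H ov\'ari--S\'os--Tur\'an theorem \cite{KST} lets us apply Theorem \ref{t:H} with $\epsilon=1/(s-1)$. Together with Theorem \ref{t:upper}, this gives the next corollary. Its lower bound improves those of \cite{DHLZ,Y} for $s\ge7$.

\begin{corollary}
For all $t\ge s\ge2$ we have $\spl(m,K_{s,t})=\tOm\big(m^{5/8+1/(16s-8)}\big)$. If $s\ge10^9$, then $\spl(m,K_{s,t})=O(m^{2/3+80s^{-1/3}})$, and Conjecture \ref{c:aks} fails.
\end{corollary}

\section{Proofs of Theorems \ref{t:lower}, \ref{t:eig} and \ref{t:tight}}\label{s:lower}
We begin with some standard facts (see, e.g., \cite{A,AKS}) and two recent results.

\begin{lemma}\label{l:facts}
Let $G$ have $n$ vertices, $m\ge1$ edges and adjacency matrix $A$.
\begin{itemize}
\item[$(\mathrm a)$] $\spl(G)=\frac14\max_{x\in[-1,1]^n}(-x^{\mathsf T}Ax)\le n\lambda(G)/4$.
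\item[$(\mathrm b)$] Neither $\spl$ nor $\lambda$ increases on passing to an induced subgraph, and $\lambda(G)\ge1$.
\item[$(\mathrm c)$] $\spl(G)\ge m/(2\chi(G))$.
\end{itemize}
\end{lemma}

\begin{lemma}[Janzer, Tomon and Yip \cite{JTY}]\label{l:jty}
Let $M$ be a real symmetric $n\times n$ matrix. If every $n'\times n'$ principal submatrix of $M$ has largest eigenvalue at least $\lambda\ge0$, then $\max_{x\in[-1,1]^n}x^{\mathsf T}Mx\ge\lambda(n-n'+1)$.
\end{lemma}

\begin{lemma}[Glock, Janzer and Sudakov \cite{GJS}]\label{l:gjs}
A graph with average degree $d$ and fewer than $d^3/12$ triangles has surplus $\Omega(d^2)$.
\end{lemma}

We use the Schur product theorem freely: if $X\succeq X'$ and $Y\succeq0$, then $X\circ Y\succeq X'\circ Y$. The next lemma is a matrix form of the Schur test. Its proof is the usual Perron--Frobenius argument for positive maps.

\begin{lemma}\label{l:schur}
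Let $P\succeq0$, and let $R,Z$ be commuting real positive definite matrices with $P\circ Z\preceq RZ$. Then every real square matrix $X$ of the same size satisfies
\[
\langle P,X\circ X\rangle\le\tfrac12\tr(RXX^{\mathsf T})+\tfrac12\tr(RX^{\mathsf T}X).
\]
\end{lemma}
\begin{proof}[\bf Proof]
Define $\mathcal S(Y)=R^{-1/4}\big(P\circ(R^{-1/4}YR^{-1/4})\big)R^{-1/4}$ on complex matrices. This map is self-adjoint and preserves the order $\preceq$ on Hermitian matrices. The positive definite matrix $Z'=R^{1/2}Z$ satisfies $\mathcal S(Z')\preceq Z'$.

Every Hermitian $Y$ lies between $-aZ'$ and $aZ'$ for some $a>0$, and then so does $\mathcal S^j(Y)$ for all $j$. Hence the powers of $\mathcal S$ are bounded, and its operator norm is at most $1$. Taking $Y=R^{1/4}XR^{1/4}$ gives
\[
\langle P,X\circ X\rangle=\langle Y,\mathcal S(Y)\rangle\le\|R^{1/4}XR^{1/4}\|^2.
\]
Now pass to an eigenbasis of $R$ and use $\sqrt{r_jr_k}\le(r_j+r_k)/2$ for its eigenvalues.
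\end{proof}

The next two lemmas lead from eigenvalues of nearly regular graphs to the surplus of arbitrary graphs.

\begin{lemma}\label{l:large}
Let $G$ have $n$ vertices, average degree $d>0$ and maximum degree at most $Kd$. Call an induced subgraph \emph{large} if it omits at most $n/(4K)$ vertices. A large subgraph with $n'$ vertices and average degree $d'$ has maximum degree at most $2Kd'$ and satisfies
\[
n'd'^2\ge nd^2/4,\qquad d'^2/n'\ge d^2/(4n).
\]
If $\lambda(G')\ge\lambda_0\ge0$ for all large subgraphs $G'$, then $\spl(G)\ge n\lambda_0/(16K)$.
\end{lemma}
\begin{proof}[\bf Proof]
A large subgraph keeps at least half of the edges, which gives the first assertions. For the last one, use Lemma \ref{l:facts}(a) and apply Lemma \ref{l:jty} to $-A$ with submatrices of order $n-\lfloor n/(4K)\rfloor$.
\end{proof}

\begin{lemma}\label{l:reg}
Let $G$ have $m\ge2$ edges and put $k=\lfloor\log m\rfloor+1$. Then either $\spl(G)\ge m/(4k)$, or $G$ has an induced subgraph $G'$ with at least $m/(4k^2)$ edges whose average degree $d$ satisfies $d_G(v)\le8k^2d$ for all $v\in V(G')$.
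\end{lemma}
\begin{proof}[\bf Proof]
Let $V_i=\{v:2^i\le d_G(v)<2^{i+1}\}$ for $0\le i<k$, and let $m_0$ be the number of edges inside these classes. A random balanced partition of the $k$ classes separates any two with probability at least $1/2+1/(2k)$. Thus $\spl(G)\ge m/(2k)-m_0$, and we may assume that $m_0>m/(4k)$. Then some $V_i$ spans at least $m/(4k^2)$ edges. As $2^i|V_i|\le2m$, the average degree of $G[V_i]$ is at least $2^i/(4k^2)$.
\end{proof}

We now prove the eigenvalue estimate. The idea is to apply Lemma \ref{l:schur} to the matrices $D_\phi A$, where $\phi$ is an eigenvector. These matrices are supported on the edges of $G$, and this makes the left side of the lemma too large unless $G$ has many triangles.

\begin{proof}[\bf Proof of Theorem \ref{t:eig}]
Part (ii) follows from (i) and Lemma \ref{l:large}. To prove (i), write $\lambda=\lambda(G)\ge1$ and suppose that
\begin{equation}\label{e:ass}
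\lambda^4<10^{-12}K^{-4}d^2/n.
\end{equation}
In particular, $d\ge10^{12}K^4\lambda^4$. Let $A$ be the adjacency matrix, and put
\[
W=A+\lambda I\succeq0,\qquad M=W+\lambda^2I.
\]
Then $W\circ W=A+\lambda^2I\preceq M$ and $\tr W=n\lambda$. Also $W^2(u,u)=d(u)+\lambda^2\le2Kd$ for every vertex $u$.

Let $\phi_1,\dots,\phi_n$ be an orthonormal eigenbasis of $W$, with eigenvalues $\theta_i\ge0$. For $T>0$, let $\Pi_T$ be the projection onto the span of the $\phi_i$ with $\theta_i\ge T$, and let $W_T=W\Pi_T$. Set
\[
C=2000K,\qquad T_0=\frac d{C\sqrt\lambda},\qquad U=W_{T_0},\qquad L=2KC\sqrt\lambda.
\]
We have $T_0\ge2\lambda$ and $U(u,u)\le W^2(u,u)/T_0\le L$. The first claim is a version of the eigenvalue recursion of Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ}.

\begin{claim}\label{c:tail}
$\tr\big((W-U)^2\big)\le3nd/C$.
\end{claim}
\begin{proof}
Let $T_1=d/(C\lambda)$, $V=W_{T_1}$ and $S=\tr V$. The rank of $V$ is at most $S/T_1$. Since $V\circ V\preceq M$, the matrix $B=M^{-1/2}(V\circ V)M^{-1/2}$ satisfies $0\preceq B\preceq I$, and its rank is at most $(S/T_1)^2$. Hence
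\[
S^2/n\le\tr(V\circ V)=\tr(WB)+\lambda^2\tr B\le n\lambda+\lambda^2S^2/T_1^2.
\]
By \eqref{e:ass} we have $\lambda^2/T_1^2\le1/(2n)$, so $S\le n\sqrt{2\lambda}$. Therefore $\sum_{\theta_i<T_0}\theta_i^2\le T_1n\lambda+T_0S\le3nd/C$.
\end{proof}

\begin{claim}\label{c:test}
For every $T\ge T_0$ and every real $n\times n$ matrix $X$,
\begin{align*}
\langle U+\tfrac13W_T,X\circ X\rangle\le{}&\|X\|^2+\tfrac14\|\Pi_TX\|^2+\tfrac14\|X\Pi_T\|^2\\
&+2L\lambda^2\big(\tr(M^{-1}XX^{\mathsf T})+\tr(M^{-1}X^{\mathsf T}X)\big).
\end{align*}
\end{claim}
\begin{proof}
We apply Lemma \ref{l:schur} with
\[
P=U+\tfrac13W_T,\qquad Z=W-\tfrac13W_T+\tfrac{\lambda^2}{L}I,\qquad R=I+\tfrac12\Pi_T+4L\lambda^2M^{-1}.
\]
The diagonal entries of $P$ are at most $4L/3$, and
\[
P\circ(W-\tfrac13W_T)\preceq(W+\tfrac13W_T)\circ(W-\tfrac13W_T)=W\circ W-\tfrac19W_T\circ W_T\preceq M.
\]
So $P\circ Z\preceq W+\frac73\lambda^2I$. On the other hand, $R$ and $Z$ are functions of $W$, with $(I+\frac12\Pi_T)Z\succeq W$ and $Z\succeq\frac2{3L}M$. Hence $RZ\succeq W+\frac83\lambda^2I\succeq P\circ Z$, as required.
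\end{proof}

For each $i$ with $\theta_i\ge T_0$, apply Claim \ref{c:test} with $T=\theta_i$ and $X=X_i:=D_{\phi_i}A$. Multiply by $\theta_i^2$ and add the inequalities. The result is $\Sigma_0\le\Sigma_1+\Sigma_2+\Sigma_3$, where
\begin{align*}
\Sigma_0&=\sum_i\theta_i^2\big(\tfrac13\langle W_{\theta_i},X_i\circ X_i\rangle-\tfrac14\|X_i\Pi_{\theta_i}\|^2\big),\\
\Sigma_1&=\sum_i\theta_i^2\big(\|X_i\|^2-\langle U,X_i\circ X_i\rangle\big),\qquad
\Sigma_2=\tfrac14\sum_i\theta_i^2\|\Pi_{\theta_i}X_i\|^2,\\
\Sigma_3&=2L\lambda^2\sum_i\theta_i^2\big(\tr(M^{-1}X_iX_i^{\mathsf T})+\tr(M^{-1}X_i^{\mathsf T}X_i)\big),
\end{align*}
and $i$ ranges over the indices with $\theta_i\ge T_0$.

\begin{claim}\label{c:sums}
We have $\Sigma_0\ge nd^2/60$, $\Sigma_1\le6Knd^2/C$, $\Sigma_2\le\frac14(6t(G)+\lambda^2nd)$ and $\Sigma_3\le12L^2\lambda^3n^2$.
\end{claim}
\begin{proof}
Since $A\circ A=A$, every matrix $B$ satisfies
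\begin{equation}\label{e:edge}
\langle B,X_i\circ X_i\rangle=\sum_u\phi_i(u)^2(BA)(u,u).
\end{equation}
Also $\|X_i\Pi_T\|^2=\sum_u\phi_i(u)^2(A\Pi_TA)(u,u)$. For $T\ge2\lambda$, comparing eigenvalues gives $W_TA\succeq A\Pi_TA$ and $W_TA\succeq\frac12W_T^2$. Thus
\[
\Sigma_0\ge\frac1{24}\sum_u\ \sum_{i,j:\,\theta_j\ge\theta_i\ge T_0}\theta_i^2\theta_j^2\phi_i(u)^2\phi_j(u)^2\ge\frac1{48}\sum_u\big(U^2(u,u)\big)^2\ge\frac{(\tr U^2)^2}{48n}.
\]
Claim \ref{c:tail} gives $\tr U^2\ge0.9nd$, and the first bound follows.

Next, $\|X_i\|^2=\langle W,X_i\circ X_i\rangle$ and $(W-U)A\preceq(W-U)^2$. By \eqref{e:edge} and Claim \ref{c:tail},
\[
\Sigma_1\le\sum_uU^2(u,u)\cdot(W-U)^2(u,u)\le2Kd\cdot3nd/C.
\]

We have $\|\Pi_{\theta_i}X_i\|^2=\sum_{j:\theta_j\ge\theta_i}(\phi_i\circ\phi_j)^{\mathsf T}A^2(\phi_i\circ\phi_j)$, and $\theta_i^2\le\theta_i\theta_j$ in this range. Moreover,
\begin{equation}\label{e:WW}
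W\circ W=\sum_{i,j=1}^n\theta_i\theta_j(\phi_i\circ\phi_j)(\phi_i\circ\phi_j)^{\mathsf T}.
\end{equation}
Hence $4\Sigma_2\le\langle W\circ W,A^2\rangle=\tr A^3+\lambda^2nd=6t(G)+\lambda^2nd$.

Finally, \eqref{e:WW} and $W\circ W\preceq M$ imply $\theta_i\theta_j(\phi_i\circ\phi_j)^{\mathsf T}M^{-1}(\phi_i\circ\phi_j)\le1$. Using $A^2\preceq W^2+\lambda^2I$ and $\lambda^2M^{-1}\preceq I$, we get
\[
\tr(M^{-1}X_iX_i^{\mathsf T})\le\sum_{j=1}^n\frac{\theta_j}{\theta_i}+1\le\frac{2n\lambda}{\theta_i}.
\]
Since $AM^{-1}A\preceq W+I$ and $\theta_i\le2n$, we also get
\[
\tr(M^{-1}X_i^{\mathsf T}X_i)=\sum_u\phi_i(u)^2(AM^{-1}A)(u,u)\le\lambda+1\le\frac{4n\lambda}{\theta_i}.
\]
So $\Sigma_3\le2L\lambda^2\cdot6n\lambda\tr U$, and $\tr U\le nL$.
\end{proof}

By Claim \ref{c:sums}, \eqref{e:ass} and the hypothesis on $t(G)$, the sums $\Sigma_1,\Sigma_2,\Sigma_3$ are at most $0.003nd^2$, $0.008nd^2$ and $0.001nd^2$, respectively. Their total is less than $nd^2/60\le\Sigma_0$, a contradiction.
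\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:lower}]
By Lemma \ref{l:reg} we may assume that $G$ has an induced subgraph $G'$, with $n$ vertices and average degree $d$, such that $nd=\tOm(m)$ and $d_G(v)\le Kd$ on $V(G')$, where $K=O(\log^2m)$. It suffices to bound $\spl(G')$.

(i) Sparseness gives $t(G')\le cK^2nd^{2-\epsilon}$. If $d^\epsilon\le800cK^2$, then $G'$ has polylogarithmic maximum degree, and $\spl(G')=\tOm(m)$ by Lemma \ref{l:facts}(c). Otherwise Theorem \ref{t:eig}(ii) yields
\[
\spl(G')=\tOm(n^{3/4}d^{1/2})=\tOm(m^{3/4}d^{-1/4}).
\]
If $t(G')<d^3/12$, then also $\spl(G')=\Omega(d^2)$ by Lemma \ref{l:gjs}. The larger of the two bounds is $\tOm(m^{2/3})$, which is enough. If $t(G')\ge d^3/12$, then $d^{2+\epsilon}\le12cK^2nd\le24cK^2m$. Hence $\spl(G')=\tOm(m^{3/4-1/(8+4\epsilon)})$, as required.

(ii) We need the following estimate.
\begin{claim}\label{c:Kr}
For each $r\ge3$ there is a constant $C_r$ with the following property. If a $K_r$-free graph $F$ has $n_0$ vertices, average degree $d_0>0$ and maximum degree at most $K_0d_0$, then $\lambda(F)\ge(2K_0)^{-C_r}(d_0^2/n_0)^{1/4}$.
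\end{claim}
\begin{proof}
We use induction on $r$. Theorem \ref{t:eig}(i) applies if $t(F)<n_0d_0^2/200$, which covers $r=3$. Otherwise some neighborhood induces a $K_{r-1}$-free graph $F_1$ with $n_1\le K_0d_0$ vertices and at least $3d_0^2/200$ edges. Its average degree $d_1$ is at least $d_0/(34K_0)$, and its maximum degree is at most $34K_0^2d_1$. Moreover, $d_1^2/n_1\ge d_0^2/(34^2K_0^3n_0)$. Since $\lambda(F)\ge\lambda(F_1)$, the induction hypothesis applies and gives the claim.
\end{proof}
Claim \ref{c:Kr} and Lemma \ref{l:large} give $\spl(G')=\tOm(n^{3/4}d^{1/2})$. As $n\ge d$, this is $\tOm(m^{5/8})$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:tight}]
It suffices to find $d$-regular $(4,\epsilon)$-sparse graphs with $n=\Theta(d^{1+\tau})$ vertices and $\lambda(G)=O(d^\tau)$. Then both terms of \eqref{e:dhlz} are $\Theta(d^{1+2\tau})$, and so is the surplus, by Theorem \ref{t:dhlz} and Lemma \ref{l:facts}(a). For $\epsilon\ge1/2$, the triangle-free graphs used by Alon \cite{A} have these parameters.

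Let $\epsilon\in[1/3,1/2]$. Take large powers of two $k$ and $q$ with $k^{1/\epsilon}/2<kq\le k^{1/\epsilon}$. Then $q\le k^2$, so $\F_{k^2}$ has an additive subgroup $S$ of order $q$. For a $k$-element set $\mathcal C\subseteq\F_{k^2}$, let $G$ be the Cayley graph of $S\times\F_{k^2}$ with connection set
\[
\{(x,cx):x\in S\setminus\{0\},\ c\in\mathcal C\}.
\]
Then $d=k(q-1)$, $k=\Theta(d^\epsilon)$ and $n=k^2q=\Theta(d^{1+\epsilon})$. The matrix $A+kI$ is a sum of $k$ indicator matrices of equivalence relations, so $\lambda(G)\le k$.

An ordered pair of adjacent neighbors of $0$ corresponds to distinct $x_1,x_2\in S\setminus\{0\}$ and $c_1,c_2,c_3\in\mathcal C$ with $(c_1+c_3)x_1=(c_2+c_3)x_2$. The $c_i$ are then all equal or all distinct. Fix $x_1,x_2$. There are $k$ triples of the first kind. Since $c_1$ and $c_3$ determine $c_2$, a random $\mathcal C$ has on average at most $k(k-1)(k-2)/(k^2-2)\le k$ triples of the second kind. So for some $\mathcal C$, every neighborhood spans at most $kq^2\le4d^2/k\le4d^{2-\epsilon}$ edges.
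\end{proof}

\section{Proof of Theorem \ref{t:upper}}\label{s:upper}
The construction starts from a Boolean function $f$ with small $\|\hat f\|_1$ whose Cayley graph has no large complete bipartite subgraph. That graph has very negative eigenvalues, which come from the negative Fourier coefficients of $f$. We arrange that the signs of the coefficients are given by a quadratic form of small rank, and then cancel these signs with Gauss sums.

Call $f:\F_2^M\to\mathbb R$ \emph{$\sigma$-signed} if $\|\hat f\|_1\le2^\sigma$ and there are linear maps $\alpha,\beta:\F_2^M\to\F_2^\sigma$ such that
\[
(-1)^{\alpha(\xi)\cdot\beta(\xi)}\hat f(\xi)\ge0\qquad\text{for all }\xi.
\]

\subsection{Cancelling the signs}
Gauss sums of binary quadratic forms in characteristic two also underlie the strongly regular graphs arising from Denniston's arcs \cite{De}. We use a family of forms in which the sign of the sum can be prescribed.

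\begin{lemma}\label{l:gauss}
Let $q$ be a power of two, let $B$ be an $\F_2$-bilinear form on $\F_q$, and put $\omega(z)=B(z,z)$. There are functions $\mu_z:\F_q^3\to\{\pm1\}$, for $z\in\F_q$, such that $\mu_{z+z'}=\mu_z\mu_{z'}$ and the matrices $M_z=(\mu_z(x+y))_{x,y\in\F_q^3}$ satisfy
\[
(-1)^{\omega(z)}M_z\succeq-2qI.
\]
\end{lemma}
\begin{proof}[\bf Proof]
Let $\mathrm{Tr}:\F_q\to\F_2$ be the trace and $\psi(x)=(-1)^{\mathrm{Tr}\,x}$, so that $\psi(x^2)=\psi(x)$. Squaring is an additive bijection and the trace form is nondegenerate. Hence there is an additive map $\varphi:\F_q\to\F_q$ with $B(z,z')=\mathrm{Tr}(z^2\varphi(z'))$. Define
\[
N_z(y_1,y_2)=z^4y_1^2+zy_1y_2+\varphi(z)y_2^2,\qquad\mu_z(a,y_1,y_2)=\psi\big(a^*N_z(y_1,y_2)\big),
\]
where $a^*=a^{-1}$ for $a\ne0$ and $0^*=1$. Since $N_z$ is additive in $z$, we have $\mu_{z+z'}=\mu_z\mu_{z'}$. The matrix $M_0$ is the all-ones matrix, so we may assume that $z\ne0$.

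Let $c\ne0$ and $\xi_1,\xi_2\in\F_q$, and put $w=N_z(\xi_2,\xi_1)/z^2$. We claim that
\begin{equation}\label{e:gauss}
\sum_{y_1,y_2}\psi\big(cN_z(y_1,y_2)+\xi_1y_1+\xi_2y_2\big)=(-1)^{\omega(z)}q\,\psi(w/c).
\end{equation}
As $\psi(cz^4y_1^2)=\psi(\sqrt c\,z^2y_1)$, the sum over $y_1$ vanishes unless $y_2=z/\sqrt c+\xi_1/(cz)$. For this $y_2$,
\[
\psi\big(c\varphi(z)y_2^2+\xi_2y_2\big)=\psi\big(z^2\varphi(z)\big)\,\psi\Big(\frac{\varphi(z)\xi_1^2}{cz^2}+\frac{z^2\xi_2^2}c+\frac{\xi_1\xi_2}{cz}\Big),
\]
which proves \eqref{e:gauss}.

The eigenvalues of $M_z$ are the sums $\sum_{a,y_1,y_2}\mu_z(a,y_1,y_2)\psi(\xi_0a+\xi_1y_1+\xi_2y_2)$. By \eqref{e:gauss}, each equals
\[
(-1)^{\omega(z)}q\Big(\psi(w)+\sum_{a\ne0}\psi\big(a(w+\xi_0)\big)\Big).
\]
The expression in parentheses is at least $-2$.
\end{proof}

\begin{lemma}\label{l:twist}
Let $f:\F_2^M\to\{0,1\}$ be $\sigma$-signed, and let $q\ge4^\sigma$ be a power of two. There is a map $\Phi:\F_q^3\to\F_2^M$ with the following property. For any labels $u_x\in\F_2^M$, $x\in\F_q^3$, join distinct $x,y\in\F_q^3$ when
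\[
f\big(\Phi(x+y)+u_x+u_y\big)=1.
\]
Then the resulting graph $G$ satisfies $\lambda(G)\le3q\,2^\sigma$.
\end{lemma}
\begin{proof}[\bf Proof]
Identify the additive group of $\F_q$ with $\F_2^\sigma\times\F_2^\sigma\times\F_2^{\log q-2\sigma}$, and apply Lemma \ref{l:gauss} with $\omega(z_1,z_2,z_3)=z_1\cdot z_2$. Put $\pi(\xi)=(\alpha(\xi),\beta(\xi),0)$, so that $\hat f(\xi)=(-1)^{\omega(\pi(\xi))}|\hat f(\xi)|$.

For each $x$, the map $\xi\mapsto\mu_{\pi(\xi)}(x)$ is a character of $\F_2^M$. Define $\Phi(x)$ by $\mu_{\pi(\xi)}(x)=(-1)^{\xi\cdot\Phi(x)}$. Let $\Delta_\xi$ be the diagonal matrix with entries $(-1)^{\xi\cdot u_x}$. By Fourier inversion,
\[
\big(f(\Phi(x+y)+u_x+u_y)\big)_{x,y}=\sum_\xi|\hat f(\xi)|\,\Delta_\xi\big((-1)^{\omega(\pi(\xi))}M_{\pi(\xi)}\big)\Delta_\xi\succeq-2q\,2^\sigma I.
\]
Setting the diagonal to zero lowers the least eigenvalue by at most $1$.
\end{proof}

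\subsection{The Boolean function}
Nisan and Wigderson \cite{NW} used iterated composition to obtain low-rank Boolean matrices of large communication complexity. We iterate a form of the Sort function of Ambainis \cite{Am}. O'Donnell, Sun, Tan, Wright and Zhao \cite{OS} showed that its iterates have sparse spectra but are not constant on large affine subspaces. Put
\[
P_1(a_0,a_1,b_0,b_1)=\tfrac12(a_0b_0+a_0b_1+a_1b_0-a_1b_1).
\]
Let $P_{j+1}$ be $P_1$ applied to four copies of $P_j$ on disjoint sets of variables. One of $b_0\pm b_1$ vanishes when $b_0,b_1\in\{\pm1\}$. So each $P_j$ is a multilinear polynomial that maps $\{\pm1\}^{4^j}$ to $\{\pm1\}$.

\begin{lemma}\label{l:sort}
For $\zeta\in[-1,1]^{4^j}$ we have $|P_j(\zeta)|\le3^{-j}\sum_i|\zeta_i|$.
\end{lemma}
\begin{proof}[\bf Proof]
By multilinearity $|P_j|\le1$ on the cube, so by induction it suffices to treat $j=1$. On each orthant, $\pm P_1(\zeta)-\frac13\sum_i|\zeta_i|$ is multilinear. Thus we only need to check $\zeta\in\{0,\pm1\}^4$. There $P_1=0$ if at most one coordinate is nonzero, $|P_1|\le1/2$ if two are, and $|P_1|\le1$ in all cases.
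\end{proof}

Fix $h\ge15$ and set
\[
N=4^h,\qquad\gamma=2h+4,\qquad\sigma=2^h(2\gamma+1)-1,\qquad\ell=\gamma\,3^{h-4}.
\]
Let $E_0=\F_2\times\F_2^{2\gamma}\times\F_2^{2\gamma}$ and $g_0(w,p,p')=(-1)^{w+p\cdot p'}$. For $j\ge1$, define $g_j:E_0^{4^j}\to\{\pm1\}$ by
\[
g_j(x_1,\dots,x_{4^j})=P_j\big(g_0(x_1),\dots,g_0(x_{4^j})\big).
\]
Write $g=g_h$ and $E=E_0^N$.

\begin{lemma}\label{l:signed}
The function $g$ is $\sigma$-signed and has mean zero.
\end{lemma}
\begin{proof}[\bf Proof]
Let $\sigma_j=2^j(2\gamma+1)-1$. We show by induction that $g_j$ is $\sigma_j$-signed, and that some vector $o$ satisfies $\xi\cdot o=1$ whenever $\hat g_j(\xi)\ne0$. The second property gives $\hat g_j(0)=0$. For $j=0$ we have
\begin{equation}\label{e:g0}
\hat g_0(0,p,p')=0,\qquad\hat g_0(1,p,p')=2^{-2\gamma}(-1)^{p\cdot p'},
\end{equation}
so the statement holds with $o=(1,0,0)$.

Suppose that it holds for $g_j$, with maps $\alpha,\beta$ and vector $o$. We have
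\[
g_{j+1}(x_0,x_1,y_0,y_1)=\frac12\sum_{i,i'\in\{0,1\}}(-1)^{ii'}g_j(x_i)g_j(y_{i'}).
\]
The four terms have disjoint Fourier supports, because $\hat g_j(0)=0$. Let $(\xi_0,\xi_1,\xi_0',\xi_1')$ lie in the support of the term $(i,i')$, and put $\xi=\xi_0+\xi_1$ and $\xi'=\xi_0'+\xi_1'$. Then $i=\xi_1\cdot o$ and $i'=\xi_1'\cdot o$, and the coefficient is $\frac12(-1)^{ii'}\hat g_j(\xi)\hat g_j(\xi')$. Its sign is therefore given by the linear maps
\[
\big(\alpha(\xi),\alpha(\xi'),\xi_1\cdot o\big)\quad\text{and}\quad\big(\beta(\xi),\beta(\xi'),\xi_1'\cdot o\big),
\]
which take values in a space of dimension $2\sigma_j+1=\sigma_{j+1}$. Moreover, $\|\hat g_{j+1}\|_1=2\|\hat g_j\|_1^2\le2^{\sigma_{j+1}}$, and $(o,o,0,0)$ serves as the new vector.
\end{proof}

The number $\sigma$ has order $\gamma2^h$. In contrast, the next lemma shows that $g$ can have a large average on a rectangle only if its density is $2^{-\Omega(\gamma3^h)}$. The proof adapts the blockwise density method from lifting theorems in communication complexity \cite{GLMWZ,GPW}.

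\begin{lemma}\label{l:rect}
For all nonempty $X,Y\subseteq E$,
\[
\E_{x\in X,\,y\in Y}\,g(x+y)\le\frac14+\frac1{\gamma3^h}\log\frac{|E|^2}{|X||Y|}.
\]
\end{lemma}
\begin{proof}[\bf Proof]
Let $\Lambda=\log|E_0|$. A \emph{cell} is a triple $R=(I,X,Y)$, with $I\subseteq\{1,\dots,N\}$ and $X,Y\subseteq E$ nonempty, such that the restriction $x_I$ is constant on $X$ and $y_I$ is constant on $Y$. Put
\begin{align*}
D(R)&=2\Lambda(N-|I|)-\log(|X||Y|)\ge0,\\
\Psi(R)&=\E_{x\in X,\,y\in Y}\,g(x+y)-3^{-h}\big(|I|+D(R)/\gamma\big).
\end{align*}
It suffices to prove that $\Psi\le1/4$, since the lemma is the case $I=\emptyset$. Let $R=(I,X,Y)$ maximize $\Psi$.

\begin{claim}\label{c:dense}
Let $J$ be a nonempty set of coordinates disjoint from $I$. For uniform $x\in X$, every value of $x_J$ has probability at most $\mathrm e\,2^{(\gamma-\Lambda)|J|}$. The same holds for $Y$.
\end{claim}
\begin{proof}
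Suppose that some value is taken on a set $X'\subseteq X$ of relative size $p>0$. Partition $X\times Y$ into the cell $(I,X\setminus X',Y)$ and the cells $(I\cup J,X',Y_\nu)$, where $Y_\nu=\{y\in Y:y_J=\nu\}$, omitting empty parts. Let $R^*=(I^*,X^*,Y^*)$ be the cell that contains a uniformly random point of $X\times Y$.

The expected average of $g$ on $R^*$ equals its average on $R$, and $\E|I^*|=|I|+p|J|$. The entropy $H(y_J)$ is at most $\Lambda|J|$, so
\begin{align*}
\E D(R^*)-D(R)&=p\Big(\log\frac1p+H(y_J)-2\Lambda|J|\Big)+(1-p)\log\frac1{1-p}\\
&\le p\Big(\log\frac{\mathrm e}p-\Lambda|J|\Big).
\end{align*}
Since $\E\Psi(R^*)\le\Psi(R)$, it follows that $\gamma|J|+\log(\mathrm e/p)-\Lambda|J|\ge0$. The argument for $Y$ is symmetric.
\end{proof}

Let $(x,y)$ be uniform in $X\times Y$, and put $\zeta_j=g_0(x_j+y_j)$. By \eqref{e:g0}, the matrix $(g_0(a+b))_{a,b\in E_0}$ has operator norm $2^{\Lambda-2\gamma}$. By Claim \ref{c:dense}, the distributions of $x_J$ and $y_J$ have squared Euclidean norm at most $\mathrm e\,2^{(\gamma-\Lambda)|J|}$. Taking the $|J|$th tensor power of the matrix, we obtain
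\[
\Big|\E\prod_{j\in J}\zeta_j\Big|\le\mathrm e\,2^{-\gamma|J|}=\mathrm e\,(16N)^{-|J|}
\]
for every nonempty $J$ disjoint from $I$.

The values $\zeta_i$ with $i\in I$ are constant. Substituting them into $P_h$ leaves a multilinear polynomial with values $\pm1$ on the discrete cube, so its coefficients lie in $[-1,1]$. Its constant term is at most $3^{-h}|I|$ by Lemma \ref{l:sort}. Hence
\[
\E\,g(x+y)\le3^{-h}|I|+\mathrm e\Big(\big(1+\tfrac1{16N}\big)^N-1\Big)\le3^{-h}|I|+\frac14,
\]
and $\Psi(R)\le1/4$.
\end{proof}

\begin{lemma}\label{l:ktt}
Let $t\ge100\ell$, let $c_{ij}\in E$ be arbitrary, and let $u_1,\dots,u_t,v_1,\dots,v_t$ be independent and uniform in $E$. Then
\[
\mathbb P\big(g(c_{ij}+u_i+v_j)=1\text{ for all }i,j\big)\le2^{-(6\ell+1)t}.
\]
\end{lemma}
\begin{proof}[\bf Proof]
Let $f_0=(1+g)/2$. By H\"older's inequality, the probability is
\[
\E_u\prod_j\E_v\prod_if_0(c_{ij}+u_i+v)\le\prod_j\Big(\E_u\Big(\E_v\prod_if_0(c_{ij}+u_i+v)\Big)^t\Big)^{1/t}.
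\]
In the $j$th factor we may translate each $u_i$ by $c_{ij}$. So the probability is at most $\E(|Y_t|/|E|)^t$, where $Y_0=E$ and $Y_i=\{y\in Y_{i-1}:g(u_i+y)=1\}$.

Call a subset of $E$ \emph{big} if its density is at least $2^{-10\ell}$. If $Y$ is big, then the set $X$ of those $u$ with $\E_{y\in Y}f_0(u+y)>3/4$ is not big. Otherwise Lemma \ref{l:rect} would give $1/2<1/4+20/81$, which is false.

Call step $i$ \emph{slow} if $Y_{i-1}$ is big and $|Y_i|>\frac34|Y_{i-1}|$. Given the earlier steps, this has probability at most $2^{-10\ell}$. If $Y_t$ is big, then at most $10\ell/\log(4/3)\le0.3t$ steps are not slow. So $Y_t$ is big with probability at most $2^t2^{-7\ell t}$, and
\[
\E(|Y_t|/|E|)^t\le2^{t-7\ell t}+2^{-10\ell t}\le2^{-(6\ell+1)t}.\qedhere
\]
\end{proof}

\subsection{The construction}
The last step is to sample from a tensor power, as Alon and Szegedy \cite{AS} and Balla \cite{Ba} did to construct nearly orthogonal vectors.

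\begin{proof}[\bf Proof of Theorem \ref{t:upper}]
Let $h$ be the largest integer with $100(2h+4)3^{h-4}\le t$. Then $h\ge15$ and $t<100(2h+6)3^{h-3}$. With $\sigma$ and $\ell$ as above, put $\eta=(\sigma+1)/(6\ell-2)$. We have $\eta\le28(2/3)^h$, and so
\[
\eta^3t\le28^3\cdot\tfrac{100}{27}(2h+6)(8/9)^h\le28^3\cdot23<80^3.
\]
Thus $\eta\le\eta_t\le0.08$. In particular, $2\sigma\le\ell$.

For a large integer $k$, define $f:E^k\to\{0,1\}$ by
\[
f(x_1,\dots,x_k)=\prod_{i=1}^k\frac{1+g(x_i)}2.
\]
By Lemma \ref{l:signed}, $f$ has mean $2^{-k}$. It is $\sigma k$-signed, as we see by concatenating the maps $\alpha$ and $\beta$ of the factors. Apply Lemma \ref{l:twist} with $q=2^{\ell k}$ and independent uniform labels $u_x\in E^k$. This gives a random graph $G_k$ on $n=2^{3\ell k}$ vertices that always satisfies $\lambda(G_k)\le3\cdot2^{(\ell+\sigma)k}$.

The $k$ coordinates of the labels are independent. By Lemma \ref{l:ktt}, the expected number of copies of $K_{t,t}$ is therefore at most
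\[
n^{2t}\,2^{-(6\ell+1)tk}=2^{-tk}.
\]
Given $u_x$, the pairs $xy$ are edges independently with probability $2^{-k}$. By Chernoff's inequality, with high probability all degrees are $(1+o(1))d$, where $d=2^{(3\ell-1)k}$. Fix a $K_{t,t}$-free outcome $G_k$ with such degrees. Since $(\ell+\sigma)/(3\ell-1)\le1/3+2\eta$, part (i) follows.

The graph $G_k$ has $m_k=(1/2+o(1))2^{(6\ell-1)k}$ edges. Since $(4\ell+\sigma)/(6\ell-1)\le2/3+\eta$, Lemma \ref{l:facts}(a) gives
\[
\spl(G_k)\le2^{(4\ell+\sigma)k}=O(m_k^{2/3+\eta}).
\]
The ratio $m_{k+1}/m_k$ tends to a constant larger than $1$. So a greedy choice writes any $m$ as a sum of numbers $m_k\le m$, each used $O(1)$ times, plus a bounded remainder. Take the corresponding disjoint union of graphs $G_k$ and single edges. It is $K_{t,t}$-free and has $m$ edges. The surplus is additive over components, so summing a geometric series proves (ii).
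\end{proof}

\section{Concluding remarks}\label{s:rem}
For every sufficiently large fixed $r$ we have shown that
\[
m^{5/8-o(1)}\le\spl(m,K_r)\le m^{2/3+O(r^{-1/3})}.
\]
The main open problem is to close this gap, and neither argument seems able to do so.

On the lower side, de Caen's construction \cite{dC} gives dense graphs that are far from every disjoint union of cliques and have surplus $O(m^{5/8})$ (see \cite{JTY}). On the upper side, Lemma \ref{l:gauss} is optimal. Suppose that $S_1,S_2,S_3$ are symmetric $n\times n$ sign matrices with $S_i\succeq-\lambda I$ whose entrywise product has all entries $-1$. Applying the Schur product theorem to the matrices $S_i+\lambda I$ gives $n-1\le(\lambda+1)^3$. Such a triple occurs among the matrices $(-1)^{\omega(z)}M_z$ whenever $\omega$ is not additive.

We did not optimize the constant $10^9$, and the construction says nothing about small forbidden graphs. It would be interesting to decide Conjecture \ref{c:abks} for $K_4$ and Conjecture \ref{c:aks} for $s=4$. Finally, the exponent $(1+2\tau)/(2+\tau)$ for $(c,\epsilon)$-sparse graphs is attained for $\epsilon\ge1/3$ by Theorem \ref{t:tight}, and it is not attained for $0<\epsilon<1/5$ by Theorem \ref{t:lower}. We do not know whether it is attained for $1/5\le\epsilon<1/3$.

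\end{document}
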